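\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rk}{rk}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\fU}{\mathfrak U}
\newcommand{\bS}{\mathbb S}
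\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\Bss}{\mathcal B^{\mathrm{ss}}}

\begin{document}
\title{Connectedness of rank two Brill--Noether loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of the Fulton--Lazarsfeld connectedness theorem for Mukai's non-abelian Brill--Noether loci.

More precisely, let $C$ be any smooth curve of genus $g\geq2$. The locus of semistable rank two bundles on $C$ with canonical determinant and at least $k$ sections is connected whenever its expected dimension $3g-3-\binom{k+1}{2}$ is positive, and it is then irreducible if $C$ is general. We also prove existence and connectedness for Mukai's loci of type~II and, in an explicit range, for bundles with arbitrary determinant. The proof computes the coherent cohomology of these loci by wall crossing to the stack of all bundles.
\end{abstract}
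\maketitle
\tableofcontents

\section{Introduction}

Two theorems of classical Brill--Noether theory hold on every smooth curve. The locus $W^r_d$ is nonempty when its expected dimension is nonnegative, by Kempf and Kleiman--Laksov, and it is connected when that dimension is positive, by Fulton--Lazarsfeld \cite{FL}. Together with the Gieseker--Petri theorem, the second result shows that on a general curve every $W^r_d$ of positive dimension is irreducible (see \cite[Chapters~V and~VII]{ACGH}).

Fix a smooth connected projective complex curve $C$ of genus $g\geq2$, with canonical bundle $K$. For a line bundle $L$ of degree $d$, let $\SU(L)$ be the moduli space of semistable rank two bundles with determinant $L$. It is a projective variety of dimension $3g-3$, and we identify its points with polystable bundles. Given a nonzero vector bundle $U$ and an integer $k\geq1$, set
\[
B^k(L,U):=\{E\in\SU(L):\ h^0(E\otimes U)\geq k\}.
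\]
Following Mukai \cite{Muk01}, we distinguish three types of such loci. They are the degeneracy loci of a general, a skew-symmetric and a symmetric matrix respectively, and their expected codimension $c$ is as follows.
\begin{description}
\item[Type I] $L$ and $U$ are arbitrary, and $k':=k-\chi(E\otimes U)\geq1$. Here $c=kk'$.
\item[Type II] $U=F^\vee$ for a rank two bundle $F$, $L=K\otimes\det F$, and $k\equiv\deg F\pmod 2$. Here $c=\binom k2$.
\item[Type III] $U=\cO_C$ and $L=K$. Here $c=\binom{k+1}2$.
\end{description}
We write $\beta:=3g-3-c$ for the expected dimension.

In this paper we extend the connectedness theorem to these loci. For type~III, the case studied by Bertram--Feinberg \cite{BF} and Mukai \cite{Muk95}, our result reads:

\begin{theorem*}[Theorem~\ref{main} and Corollary~\ref{general}]
Assume that $\beta=3g-3-\binom{k+1}2$ is positive. On every curve $C$ the locus $B^k(K,\cO_C)$ is nonempty and connected. If $C$ is general, it is an irreducible normal variety of dimension $\beta$, its general point is a stable bundle, and its structure sheaf has no cohomology in degrees $0<i<\beta$.
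\end{theorem*}

For type~II we prove that, for every $C$ and every $F$, the locus is nonempty if $\beta\geq0$ and connected if $\beta>0$. For type~I the corresponding statement is false in general (Example~\ref{sharp}), and we prove it under an additional inequality. That inequality is automatic when $\beta>0$ and $1/3\leq k/k'\leq3$. Under the same inequality we also treat bundles with varying determinant (Corollary~\ref{typeI}).

The classical proof rests on the ampleness of a bundle of homomorphisms on the Jacobian, which is not available in rank two. We work instead with a virtual structure sheaf $\cR$ of the Brill--Noether locus. This is a perfect complex on the stack of semistable bundles, supported on the locus and equipped with a map $\cO\to\cR$. We show that this map is bijective on cohomology in degrees less than $\beta$ and injective in degree $\beta$ (Theorem~\ref{lefschetz}). Existence and connectedness both follow by looking at $H^0$.

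Let $P$ be the complex that computes the cohomology of $E\otimes U$, and let $\Theta$ be the determinant line bundle. The proof has two parts, which we describe for type~III. First, the cone of $\cO\to\cR$ is an iterated extension of direct summands of complexes
\[
\Theta^{-s}\otimes P^{\otimes N}[m],\qquad s\geq1,\quad m\leq c,\quad N\leq (k+1)^2/4.
\]
Second, $\Theta^{-s}\otimes P^{\otimes N}$ has no cohomology in degrees less than $3g-3$, provided that $N<2g-2$. Under that condition, and after Serre duality when $s\geq3$, the unstable strata can be added one at a time without changing cohomology. One arrives at the stack of all bundles, where Teleman's Borel--Weil--Bott theorem applies. The two parts fit together because $\beta\geq0$ means $2g-2\geq k(k+1)/3$.

In {\bf Section~2} we set up notation and quote what we need on moduli of bundles. In {\bf Section~3} we present the Brill--Noether loci as degeneracy loci and define $\cR$. {\bf Section~4} is combinatorial, and it establishes the first part of the proof (Theorem~\ref{filtration}) for arbitrary degeneracy loci of the three types. {\bf Section~5} contains the wall crossing and the second part (Theorem~\ref{vanishing}). In {\bf Section~6} we combine the two and discuss some special cases.

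\subsection{Motivation and related work}
The loci of types~II and~III include Fano threefolds of genus $7$ and $9$, as well as K3 surfaces \cite{Muk01}. Mukai proposed several problems of Brill--Noether type for bundles with canonical determinant in \cite{Muk95}. The analogue of the Gieseker--Petri theorem was proved by Teixidor i Bigas \cite{Tei08}. Existence was conjectured by Bertram and Feinberg \cite{BF} (see also \cite[Problem~4.11]{Muk95}). It was proved in large ranges by degeneration \cite{Tei04,Zha}, and by computing fundamental classes on the Hecke correspondence \cite{LNP}.

Neither method of proving existence bounds the number of components. To our knowledge, connectedness and irreducibility in types~II and~III were known only for few sections or in low genus, where the loci have explicit descriptions \cite{BF,Muk01,OPP}. We know of no earlier existence theorem covering the whole expected range in type~II. For type~I we refer to the survey \cite{New}, and to \cite{HHN} for nontrivial $U$.

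The wall-crossing argument of Section~5 is Teleman's quantization argument \cite{Tel00}. It was applied to index bundles by Teleman--Woodward \cite{TW} and extended to derived categories by Halpern-Leistner \cite{HL}. Related vanishing theorems in odd degree were obtained from stable pairs by Tevelev--Torres \cite{TT}. The filtration of Section~4 is modelled on the linear strands of determinantal resolutions, as described by Pragacz--Weyman \cite{PW} and Sam \cite{Sam}. We construct it directly, because we need it globally and with a bound on the number of tensor factors.

\section{Notation and preliminaries}

\subsection{Complexes}
Tensor products and pullbacks of complexes are derived. We say that a complex is \emph{built from} a list of complexes if it is obtained from them by finitely many extensions. No shifts are allowed in this process. Thus if $H^i$ vanishes for every complex in the list, it vanishes for every complex built from the list.

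Symmetric powers of bounded complexes of vector bundles are taken with the Koszul sign rule. Since we work over $\CC$, they are direct summands of tensor powers, and they respect quasi-isomorphisms. A termwise locally split filtration of a complex $Q$ induces one of $\Sym^aQ$, with associated graded $\Sym^a(\operatorname{gr}Q)$. For a vector bundle $W$ we have $\Sym^x(W[\pm1])=\bigwedge^xW[\pm x]$ and $\Sym^y(W[2])=\Sym^yW[2y]$. We write $\PP(W)$ for the bundle of lines in $W$.

\subsection{Partitions}\label{partitions}
A \emph{partition with $j$ rows} is a sequence $\lambda=(\lambda_1\geq\dots\geq\lambda_j\geq0)$, so rows may be empty. We set $|\lambda|=\sum\lambda_i$ and denote by $\bS_\lambda$ the Schur functor. For a vector bundle $W$ of rank $j$ we use the following cases of the theorems of Pieri and Bott \cite[Chapters~2 and~4]{Wey}.
\begin{enumerate}
\item $\bS_\lambda W^\vee\otimes\bigwedge^xW^\vee$ is a direct sum of bundles $\bS_\mu W^\vee$, where $\mu$ is obtained from $\lambda$ by adding $x$ boxes, at most one in each row.
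\item If $y\leq\lambda_j$, then $\bS_\lambda W^\vee\otimes\Sym^yW$ is a direct sum of bundles $\bS_\mu W^\vee$, where $\mu$ is a partition obtained from $\lambda$ by removing $y$ boxes.
\item On the bundle of hyperplanes $W'\subset W$, the derived pushforward of $\bS_{(\lambda_1,\dots,\lambda_{j-1})}W'^\vee\otimes(W/W')^{-\lambda_j}$ is $\bS_\lambda W^\vee$.
\end{enumerate}

\subsection{Moduli of bundles}\label{moduli}
Let $\cB$ be the stack of rank two bundles $E$ on $C$ with an isomorphism $\det E\cong L$. It is smooth and connected of dimension $3g-3$. We denote by $\Bss$ the semistable locus, by $E$ also the universal bundle, and by $\pi$ any projection with fiber $C$. For $z\in C$, the \emph{evaluation bundle} $E_z$ on $\cB$ has trivial determinant. Set
\[
\Theta:=(\det R\pi_*E)^{-1}.
\]
Since each $\det E_z$ is trivial, $\Theta$ does not change if $E$ is twisted by a line bundle on $C$. The groups $\Pic\cB$ and $\Pic\Bss$ are freely generated by $\Theta$, and $\omega_\cB\cong\Theta^{-4}$ (see \cite{DN,BLS}).

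Let $q\colon\cP_z:=\PP(E_z)\to\cB$, with tautological line bundle $\tau\subset E_z$. Its relative canonical bundle is $\tau^2$. The Hecke modification $E':=\ker(E\to E_z/\tau)$ defines a second $\PP^1$-bundle $q'\colon\cP_z\to\cB'$, where $\cB'$ is the stack of bundles with determinant $L(-z)$. For $q'$, the line bundle $\tau$ is the tautological quotient of $E'_z$. Taking determinants of cohomology gives
\begin{equation}\label{hecke}
q^*\Theta\cong q'^*\Theta'\otimes\tau .
\end{equation}

\begin{theorem}[Teleman \cite{Tel98}; see also {\cite[Section~9]{Tel00}}]\label{teleman}
Let $z_1,\dots,z_t$ be distinct points of $C$, let $\ell\geq0$, and let $0\leq a_j\leq\ell$ for all $j$. Then
\[
H^i\Big(\cB,\ \Theta^\ell\otimes\bigotimes_j\Sym^{a_j}E_{z_j}\Big)=0\qquad\text{for } i>0.
\]
\end{theorem}

The references treat $\mathrm{SL}_2$-bundles, which gives the case of even $d$ after twisting by a line bundle. For odd $d$, pull back to $\cP_z$ for a new point $z$ and push forward to $\cB'$. By \eqref{hecke} this replaces $\Theta^\ell$ with $\Theta'^\ell\otimes\Sym^\ell E'_z$, so the even case applies.

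\section{Brill--Noether loci and their virtual structure sheaves}

In this section we attach a complex $\cR$ to a degeneracy locus of any of the three types. We then recall how Brill--Noether loci fit into this setting.

\subsection{Degeneracy data}

\begin{definition}
A \emph{datum of type I} on a stack consists of vector bundles $A$, $B$ and a map $\varphi\colon A\to B^\vee$.

A \emph{datum of type II} (resp.\ \emph{III}) consists of a vector bundle $V$ of rank $2b$ with a nondegenerate symmetric (resp.\ alternating) form $V\otimes V\to\cO$, and two isotropic subbundles $A,B\subset V$ of rank $b$. We then let $\varphi$ be the map $A\to V/B=B^\vee$. In type~II the parity of $\dim(A\cap B)$ is locally constant, and we require it to be constant.

In all cases $P:=[A\xrightarrow{\varphi}B^\vee]$ is placed in degrees $0$ and $1$. We set $\chi:=\rk P$ and $P^\dagger:=P^\vee[-1]$.
\end{definition}

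Fix $k\geq1$. We always assume that $A$ and $B$ have rank greater than $k+1$. In type~I we assume $k':=k-\chi\geq1$, and in type~II we assume $\dim(A\cap B)\equiv k\pmod2$. We define $c$ as in the introduction.

Data with given type, ranks and parity are classified by a smooth stack $\fU=[X/\Gamma]$. In type~I, $X$ is a space of matrices and $\Gamma$ is a product of two general linear groups. In the other types, $X$ is a variety of pairs of maximal isotropic subspaces and $\Gamma$ is $\mathrm O_{2b}$ or $\mathrm{Sp}_{2b}$.

For $0\leq j\leq k$, let $p_j\colon G_j\to\fU$ be the projective morphism that parameterizes the rank $j$ subbundles $W\subset A$ with $\varphi|_W=0$. In types~II and~III this condition means $W\subset B$. The stack $G_j$ carries a \emph{reduced datum} of the same type, namely
\[
A/W\to B^\vee\quad\text{in type I},\qquad\qquad A/W,\ B/W\subset W^\perp/W\quad\text{in types II and III}.
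\]
We use a prime for the objects attached to it. The group $\Gamma$ acts transitively on the subspaces $W$ of dimension $j$ (isotropic ones in types~II and~III). Therefore $G_j=[X'/\Gamma_W]$, where the stabilizer $\Gamma_W$ surjects onto $\Gamma'$. In particular $G_j$ is smooth, and so is the morphism $G_j\to\fU'=[X'/\Gamma']$.

\begin{definition}
Let $f\colon\cM\to\fU$ classify a datum on a stack $\cM$ of finite type, and let $Z\subset\cM$ be the locus where $\dim\ker\varphi\geq k$. The \emph{virtual structure sheaf} of $Z$ is the perfect complex
\[
\cR:=f^*Rp_{k*}\cO_{G_k}.
\]
It is acyclic outside $Z$, and it comes with a unit map $\cO_\cM\to\cR$.
\end{definition}

\begin{lemma}\label{criterion}
If $H^0(\cM,\cR)\neq0$, then $Z$ is nonempty. If $H^0(\cM,\cR)$ has dimension one, then $Z$ is connected.
\end{lemma}
\begin{proof}
The first claim is clear. Suppose that $Z=Z_1\sqcup Z_2$, with both parts closed and nonempty. Then $\cR=\cR_1\oplus\cR_2$, with $\cR_i$ supported on $Z_i$. For a point $z$ of $Z_i$, lift $f(z)$ to a point of $G_k$. Evaluation at this lift gives a map $z^*\cR\to\CC$ that sends the unit to $1$. Hence the unit has a nonzero component in each $H^0(\cM,\cR_i)$.
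\end{proof}

\subsection{The Brill--Noether data}\label{BNdata}
Fix $L$, $U$ and $k$ of one of the three types. In order to treat fixed and varying determinant together, we let $J$ be either the point $\{\cO_C\}$ or all of $\Pic^0C$. In types~II and~III we always take the point. Let $\Xi$ be a Poincar\'e bundle on $C\times J$, and set
\[
\cM:=\Bss\times J,\qquad \cE:=E\otimes U\otimes\Xi,\qquad \beta_J:=\dim\cM-c=\beta+\dim J.
\]
Choose an effective divisor $D$ on $C$ of large degree. In type~I take $A=\pi_*\cE(D)$ and $B^\vee=\pi_*(\cE(D)/\cE)$.

In the other types we follow Mumford \cite{Mum} and Mukai \cite{Muk01}. The bundle $\cE$ has a nondegenerate $K$-valued form. In type~II it is the polarization of the determinant on $\mathcal Hom(F,E)$, and in type~III it is the wedge product. The sum of residues defines a nondegenerate form on $V=\pi_*(\cE(D)/\cE(-D))$, for which $A=\pi_*\cE(D)$ and $B=\pi_*(\cE/\cE(-D))$ are maximal isotropic. In type~II the parity of $h^0(F^\vee\otimes E)$ is therefore constant in families. For $E=L_1\oplus L_2$, Serre duality shows that it is the parity of $\chi(F^\vee\otimes L_1)$, that is, of $\deg F$.

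In every case $P\cong R\pi_*\cE$, and $Z$ consists of the pairs $(E,\xi)$ with $h^0(E\otimes U\otimes\xi)\geq k$. Passing to the associated polystable bundle does not decrease $h^0$. Hence, when $J$ is a point, the image of $Z$ in $\SU(L)$ is $B^k(L,U)$.

\begin{definition}
A \emph{Picard complex} is a complex on $\cM$ of the form $R\pi_*(E\otimes U'\otimes\Xi^{\pm1})$, where $U'$ is a vector bundle on $C$.
\end{definition}

If $Q$ is a Picard complex then so is $Q^\vee[-1]$, by relative duality and the isomorphism $E^\vee\cong E\otimes L^{-1}$. In particular $P$ and $P^\dagger$ are Picard complexes.

\begin{lemma}\label{det}
We have $\det P\cong\Theta^{-\rk U}\boxtimes\vartheta^{-1}$ for an ample line bundle $\vartheta$ on $J$.
\end{lemma}
\begin{proof}
Filtering $U$ by line bundles, we see that $\det P\otimes\Theta^{\rk U}$ is trivial on each $\Bss\times\{\xi\}$. It therefore descends to $\SU(L)\times J$, and by the seesaw principle it is pulled back from $J$. If $J=\Pic^0C$, filter $E\otimes U$ by line bundles for a fixed $E$. This shows that the restriction of $\det P$ to $\{E\}\times J$ is numerically $-2\rk U$ times the theta divisor.
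\end{proof}

\section{Combinatorial aspects of the virtual structure sheaf}

This section takes place on the universal stack $\fU$, and the curve plays no role. We compute $Rp_{k*}\cO_{G_k}$ by forgetting one line of $W$ at a time, and we record the process by moves on partitions.

\subsection{A line bundle}
In types~I and~III set $\Pi:=\det P=\det A\otimes\det B$.

In type~II we need a square root of $\det P$, which comes from the theory of spinors \cite{Che}. Let $\Delta:=\Cl(V)/\Cl(V)B$ be the spinor module over the Clifford algebra. It is locally free of rank one over $\bigwedge A\subset\Cl(V)$. Hence the elements killed by $A$ form a line bundle $\Delta^A$, which is homogeneous of parity $b-\dim(A\cap B)$. Set
\[
\Pi:=\det A\otimes(\Delta^A)^\vee .
\]
Let $y\mapsto y^t$ be the reversal of $\Cl(V)$. The map $x\otimes w\otimes y\mapsto xwy^t$ is an isomorphism $\Delta\otimes\det B\otimes\Delta\to\Cl(V)$. It takes $\Delta^A\otimes\det B\otimes\Delta^A$ to the line killed by $A$ on both sides, which is $\det A$. Thus $\Pi^2\cong\det P$. On $G_j$, the spinor module of the reduced datum is the part of $\Delta$ killed by $W$, so reduction does not change $\Delta^A$.

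In all three types we conclude that, on $G_j$,
\begin{equation}\label{Piprime}
\Pi'\cong\Pi\otimes(\det W^\vee)^{e},\qquad\text{where } e=1 \text{ in types I, II and } e=2\text{ in type III}.
\end{equation}

\subsection{Forgetting one line}
Write $\cO(1)=W^\vee$ on $G_1$. Parts (1) and (2) of the next result are the usual Eagon--Northcott computation (see \cite[Section~A2.6]{Eis95} and \cite{Jia}).

\begin{proposition}\label{step}
For $a\geq0$, the complex $Rp_{1*}\cO(a)$ is built from the following complexes.
\begin{enumerate}
\item In type I: $\Sym^aP^\vee$ and, if $a\leq-\chi$, also $\Pi\otimes\Sym^{-\chi-a}P\,[1-\chi]$.
\item In type III: $\Sym^aP^\vee$ and, if $a=0$, also $\Pi[1]$.
\item In type II: $\Sym^{a-2i}P^\vee[2i]$ for $0\leq2i\leq a$ and, if $a\equiv\dim(A\cap B)\pmod2$, also $\Pi[a+1]$.
\end{enumerate}
For $a=0$, the cone of the unit $\cO\to Rp_{1*}\cO$ is the complex involving $\Pi$, or zero if there is none. Part (3) holds for data of either parity.
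\end{proposition}

\begin{proof}
Put $\alpha=\rk A$ and $b=\rk B$. From $G_1=[X'/\Gamma_W]$ we find that $\dim G_1-\dim\fU$ equals $\chi-1$ in types~I and~III, and $0$ in type~II.

In types~I and~III, then, $G_1\subset\PP(A)$ has codimension $b$, and it is the zero locus of a section of $B^\vee(1)$. So $\cO_{G_1}(a)$ has a Koszul resolution with $\bigwedge^iB\otimes\cO(a-i)$ in degree $-i$. The terms with $i\leq a$ form a subcomplex whose pushforward is $\Sym^aP^\vee$. The terms with $a<i<a+\alpha$ have zero pushforward. For $i\geq a+\alpha$ the only direct image is
\[
\Pi\otimes\Sym^{i-a-\alpha}A\otimes\textstyle\bigwedge^{b-i}B^\vee,
\]
in total degree $\alpha-1-i$. By relative duality these terms form the complex $\Pi\otimes\Sym^{-\chi-a}P\,[1-\chi]$. This proves (1) and (2).

In type~II, let $\mathcal Q\subset\PP(V)$ be the quadric bundle and $v\colon\cO(-1)\to V$ the tautological vector. Let $\Delta_i\subset\Delta$ be the image of $V^{\otimes i}$. Then $\Delta_{i-2}\subset\Delta_i$, with quotient $\bigwedge^iB^\vee$, and for $i\geq b-1$ the bundle $\Delta_i$ is the whole even or odd part of $\Delta$. Since $v^2=0$ on $\mathcal Q$, the transposes of multiplication by $v$ define a complex $\cK$ with $\Delta_i^\vee\otimes\cO(-i)$ in degree $-i$, for $i\geq0$. In a local splitting $V=B\oplus B^\vee$, this is Tate's resolution of $\cO_{\PP(B)}$ on the hypersurface $\mathcal Q$ (\cite{Tat}, \cite[Section~7]{Eis80}). The smooth substacks $\PP(A)$ and $\PP(B)$ of $\mathcal Q$ meet in $G_1$, which has the expected dimension. Hence the restriction of $\cK(a)$ to $\PP(A)$ resolves $\cO_{G_1}(a)$. We cut it into three ranges as before.

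The terms with $i\leq a$ push forward to a complex with terms $\Delta_i^\vee\otimes\Sym^{a-i}A^\vee$. The filtrations $\Delta_i\supset\Delta_{i-2}\supset\cdots$ are compatible with $v$, which acts on the graded pieces by wedge product with $\varphi(v)$. So this complex is built from the $\Sym^{a-2h}P^\vee[2h]$ with $0\leq2h\leq a$. The terms with $a<i<a+b$ have zero pushforward.

The remaining terms are a truncation of a $2$-periodic complex. That complex is exact, because multiplication by a vector not orthogonal to $v$ gives a local contracting homotopy. The truncation is therefore quasi-isomorphic to $\cN^\vee(-b)[a+b]$, where $\cN$ is the kernel of $v$ on $\Delta_{a+b}$. By relative duality for $p\colon\PP(A)\to\fU$, its pushforward is
\[
\det A\otimes(Rp_*\cN)^\vee[a+1].
\]
Locally $\Delta\cong\bigwedge A$, with $v$ acting by wedge product. The kernel of $v$ on $\bigwedge^{b-r}A$ is $\det A\otimes\Omega_p^r(r)$, and by Bott's formula this has zero pushforward for $r>0$. Thus $Rp_*\cN$ is $\Delta^A$ if this line bundle has parity $a+b$, and it is zero otherwise. This proves (3).

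For $a=0$ the first range consists of the single term $\cO$, which gives the assertion about the unit.
\end{proof}

\subsection{Moves on partitions}
For a partition $\lambda$ with $j$ rows, set $T_j(\lambda):=Rp_{j*}\bS_\lambda W^\vee$. In particular $T_k(0)=Rp_{k*}\cO$ and $T_0(\varnothing)=\cO$.

\begin{definition}
A \emph{term of height $j$} is a complex
\[
\Pi^s\otimes Q\otimes T_j(\lambda)[m],
\]
where $Q$ is a direct summand of $(P^\dagger)^{\otimes N'}\otimes P^{\otimes N''}$. We regard $\lambda$, $s$, $m$, $N'$ and $N''$ as part of the term.
\end{definition}

\begin{lemma}\label{moves}
A term of height $j\geq1$ is built from terms of height $j-1$. Each of these is obtained by deleting the last row of $\lambda$, of length $a=\lambda_j$, and making one of the following moves.
\begin{description}
\item[Ordinary move] Write $a=n+x+y+2i$ with nonnegative summands, where $y=i=0$ in type I and $i=0$ in type III. Add $x$ boxes to the remaining rows and then remove $y$ boxes. Increase $N'$ by $n$ and $m$ by $n+2y+2i-x$.
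\item[Special move, type I] This requires $j>\chi$. Add some number $z$ of boxes, at most one in each remaining row. Increase $s$ by $1$, $N''$ by $z-a-\chi$, and $m$ by $2j-1-\chi-z$.
\item[Special move, types II and III] This requires $a\equiv k-j+1\pmod2$ in type II and $a=0$ in type III. Add $e$ boxes to each remaining row. Increase $s$ by $1$ and $m$ by $a+1$.
\end{description}
\end{lemma}

\begin{proof}
Consider the stack of flags $W\subset\widetilde W$ with $W\in G_{j-1}$ and $\widetilde W\in G_j$. Over $G_j$ it is the bundle of hyperplanes in $\widetilde W$. Over $G_{j-1}$ it is the base change of $p'_1\colon G'_1\to\fU'$ along the smooth morphism $G_{j-1}\to\fU'$. Put $\mu=(\lambda_1,\dots,\lambda_{j-1})$. By \S\ref{partitions}(3), flat base change and the projection formula,
\[
T_j(\lambda)\cong Rp_{j-1\,*}\big(\bS_\mu W^\vee\otimes Rp'_{1*}\cO(a)\big).
\]
We apply Proposition~\ref{step} to the reduced datum.

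The complex $P'^\vee$ is quasi-isomorphic to
\[
[\,W\to B\to A^\vee\to W^\vee\,],
\]
placed in degrees $-2,\dots,1$, where the first term is omitted in type~I. Thus $\Sym^{a-2i}P'^\vee[2i]$ is built from the complexes
\[
\Sym^nP^\vee\otimes\textstyle\bigwedge^xW^\vee\otimes\Sym^yW\,[2y+2i-x],\qquad n+x+y+2i=a.
\]
Here $\Sym^nP^\vee$ is a summand of $(P^\dagger)^{\otimes n}[n]$. Every row of $\mu$ has length at least $a\geq y$, so both Pieri rules of \S\ref{partitions} apply. This gives the ordinary moves.

In types~II and~III the remaining complex is $\Pi'[a+1]$, and \eqref{Piprime} gives the special move. Note that in type~II the reduced datum has parity $k-(j-1)$.

In type~I we have $\chi'=\chi-j+1$, and the remaining complex occurs only if $\chi'\leq0$, that is, if $j>\chi$. The complex $P'$ is quasi-isomorphic to $[W\to A\to B^\vee]$ in degrees $-1,0,1$. Hence $\Pi'\otimes\Sym^{-\chi'-a}P'\,[1-\chi']$ is built from
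\[
\Pi\otimes\Sym^nP\otimes\det W^\vee\otimes\textstyle\bigwedge^xW\,[x+1-\chi'],\qquad n+x=-\chi'-a.
\]
Put $z=j-1-x$. Then $\det W^\vee\otimes\bigwedge^xW=\bigwedge^zW^\vee$ and $n=z-a-\chi$, and the shift is $2j-1-\chi-z$.
\end{proof}

\subsection{The filtration}
Define
\begin{equation}\label{N0}
N_0:=\begin{cases}
\displaystyle\max_{1\leq s\leq\min(k,k')}s(k+k'-2s)&\text{in type I},\\
(k-1)^2/4&\text{in type II},\\
(k+1)^2/4&\text{in type III}.
\end{cases}
\end{equation}

\begin{theorem}\label{filtration}
For any datum, the cone of $\cO\to\cR$ is built from complexes $\Pi^s\otimes Q[m]$, where $s\geq1$, $m\leq c$, and $Q$ is a direct summand of a tensor product of at most $N_0$ factors, each equal to $P$ or $P^\dagger$.
\end{theorem}

\begin{proof}
It suffices to work on $\fU$. Starting from $T_k(0)$ and applying Lemma~\ref{moves} $k$ times, we reach terms of height $0$. Until the first special move, the term at height $j$ is just $T_j(0)$. By Proposition~\ref{step}, the cone of the natural map $T_{j-1}(0)\to T_j(0)$ is built from the results of special moves. So the cone of $\cO=T_0(\varnothing)\to T_k(0)$ is built from the endpoints of the sequences that contain a special move.

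Fix such a sequence. Let its special moves start at heights $j_1>\dots>j_s$, and let $a_1,\dots,a_s$ be the lengths of the rows they delete. We bound the final values of $m$ and of $N:=N'+N''$. The effect of a move starting at height $j$ is:
\[
\begin{array}{l|c|c}
&\text{change in }m+|\lambda|&\text{change in }N'+|\lambda|\\\hline
\text{ordinary}&-x&-2y-2i\\
\text{special, type I}&2j-1-\chi-a&z-a\\
\text{special, types II and III}&e(j-1)+1&e(j-1)-a
\end{array}
\]
Both quantities start at $0$, and $|\lambda|=0$ at the end.

In types~II and~III we have $N''=0$. Let $y_u$ be the total number of boxes that ordinary moves remove from row $j_u$. Before it is deleted, this row receives $e$ boxes from each of $u-1$ special moves. Therefore
\begin{equation}\label{rows}
a_u+y_u\geq e(u-1),\qquad N\leq\sum_{u=1}^s\big(e(j_u-1)-a_u-2y_u\big),\qquad m\leq\sum_{u=1}^s\big(e(j_u-1)+1\big).
\end{equation}

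\emph{Type III.} Here $e=2$ and $a_u=0$. A special move leaves no empty row, so the next move is ordinary. Thus $j_u\leq k-2u+2$, and \eqref{rows} gives
\begin{align*}
N&\leq\sum_{u=1}^s(2k-8u+6)=2s(k+1-2s)\leq\frac{(k+1)^2}4,\\
m&\leq\sum_{u=1}^s(2k-4u+3)=s(2k+1-2s)\leq\binom{k+1}2 .
\end{align*}

\emph{Type II.} Here $e=1$. The parity condition forces the first move to be ordinary. Thus $j_u\leq k-u$, and \eqref{rows} gives
\[
N\leq\sum_{u=1}^s(k-2u)=s(k-1-s)\leq\frac{(k-1)^2}4,\qquad m\leq\sum_{u=1}^sj_u\leq\binom k2 .
\]

\emph{Type I.} The $j_u$ are distinct and satisfy $\max(0,\chi)<j_u\leq k$. So $s\leq\min(k,k')$ and $j_u\leq k-u+1$. Hence
\[
m\leq\sum_{u=1}^s(2j_u-1-\chi)\leq s(k+k'-s)=kk'-(k-s)(k'-s)\leq kk'.
\]
Let $z_u$ be the number of boxes added by the $u$-th special move. Then $N'=\sum(z_u-a_u)$ and $N''=N'-s\chi$. Rows never shrink in type~I, so every box added to one of the rows $j_1,\dots,j_s$ is counted in $\sum a_u$. Each of the other $k-s$ rows receives at most one box from each special move. Thus $N'\leq s(k-s)$, and $N\leq 2s(k-s)-s\chi=s(k+k'-2s)$.
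\end{proof}

\section{Wall crossing and vanishing}

We return to the setting of Subsection~\ref{BNdata}. The goal of this section is Theorem~\ref{vanishing}. We first study evaluation bundles on the whole stack $\cB$, then remove the unstable strata, and finally let the evaluation points vary.

\subsection{The stack of all bundles}
For $\mathbf y=(y_1,\dots,y_N)\in C^N$, put $E_{\mathbf y}:=E_{y_1}\otimes\dots\otimes E_{y_N}$, and let $\#\mathbf y$ be the number of distinct points among the $y_i$. For $\ell\geq0$ the next result is a consequence of the full Borel--Weil--Bott theorem of \cite{Tel98}. We derive it from Theorem~\ref{teleman} by Demazure's method \cite{Dem}, which also covers negative $\ell$.

\begin{proposition}\label{bwb}
The group $H^i(\cB,\Theta^\ell\otimes E_{\mathbf y})$ vanishes for $i>N-\#\mathbf y$. If $\ell<0$, it vanishes for all $i$.
\end{proposition}

\begin{proof}
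Let $z_1,\dots,z_t$ be the distinct points of $\mathbf y$, with multiplicities $n_1,\dots,n_t$. Then $E_{\mathbf y}$ is a direct sum of bundles $\bigotimes_j\Sym^{a_j}E_{z_j}$ with $a_j\leq n_j$. Fix one summand and a point $z\in C$, and let $\cG$ be the product of the factors at the points $z_j\neq z$. For $a\in\mathbb Z$ set
\[
\mathsf H^i(a):=H^i(\cP_z,\ \Theta^\ell\otimes\cG\otimes\tau^{-a}).
\]
Pushing forward by $q$ gives $\mathsf H^i(a)\cong H^i(\cB,\Theta^\ell\otimes\cG\otimes\Sym^aE_z)$ for $a\geq0$, and
\[
\mathsf H^i(-1)=0,\qquad \mathsf H^i(a)\cong\mathsf H^{i-1}(-2-a)\quad\text{for }a\leq-2.
\]
The bundle $\cG$ is also a pullback under $q'$, and $\Theta^\ell\otimes\tau^{-a}\cong\Theta'^\ell\otimes\tau^{\ell-a}$ by \eqref{hecke}. Pushing forward by $q'$ therefore gives
\[
\mathsf H^i(\ell+1)=0,\qquad \mathsf H^i(a)\cong\mathsf H^{i-1}(2\ell+2-a)\quad\text{for }a\geq\ell+2.
\]

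If $\ell<0$, one of these four rules applies to every integer $a$. So all the groups $\mathsf H^i(a)$ vanish, by induction on $i$.

Let $\ell\geq0$ and $a>\ell$. Then $\mathsf H^i(a)$ is zero, or is isomorphic to $\mathsf H^{i-1}(a')$ with $0\leq a'=2\ell+2-a\leq a-2$, or to $\mathsf H^{i-2}(a')$ with $0\leq a'=a-2\ell-4\leq a-4$. In each case the exponent drops by at least twice as much as the degree. We repeat this at each $z_j$ until all exponents lie in $[0,\ell]$, and then apply Theorem~\ref{teleman}. The summand thus has no cohomology in degrees above $\sum_j\lfloor a_j/2\rfloor$, and this number is at most $\sum_j(n_j-1)=N-\#\mathbf y$.
\end{proof}

\subsection{The unstable strata}
We will need Serre duality, so we replace $\Bss$ by a proper stack of parabolic bundles. Fix $x\in C$ and write $\cP=\cP_x$. For a line subbundle $L_1\subset E$ with quotient $L_2$, put $\delta=\deg L_1-\deg L_2$. Put $\varepsilon=1$ if $\tau=(L_1)_x$, and $\varepsilon=0$ otherwise. We say that $L_1$ \emph{destabilizes} $(E,\tau)$ if $\delta>0$ or $(\delta,\varepsilon)=(0,1)$.

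Let $\cH\subset\cP$ be the open locus where no subbundle destabilizes. If $d$ is odd, it is the locus where $E$ is stable. If $d$ is even, it is the locus where $E'$ is stable. In both cases $\cH$ is contained in $q^{-1}(\Bss)$ and is a $\mu_2$-gerbe over a smooth projective variety of dimension $3g-2$. Serre duality holds on $\cH$, with
\begin{equation}\label{canonical}
\omega_\cH\cong\Theta^{-4}\otimes\tau^2.
\end{equation}

A destabilizing subbundle is unique. The complement of $\cH$ is thus the disjoint union of the Harder--Narasimhan strata $S_{\delta,\varepsilon}$, which parameterize the triples $(E,\tau,L_1)$ with given invariants. Each stratum is smooth, and it is closed in the complement of the lexicographically larger ones. Comparing the traceless endomorphisms that preserve $\tau$ with those that also preserve $L_1$, one finds that its normal bundle $\cN$ has fibers
\[
H^1\big(C,\ L_1^{-1}\otimes L_2(-\varepsilon x)\big),\qquad\text{of dimension}\quad \kappa:=g-1+\delta+\varepsilon .
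\]
The \emph{split points} of $S_{\delta,\varepsilon}$ are those where $E=L_1\oplus L_2$ and $\tau$ is the fiber of one summand. There the group $\mathbb G_m$ acts by automorphisms, with weight $1$ on $L_1$ and $-1$ on $L_2$. By the \emph{weights} of a vector bundle along the stratum we mean the weights of $\mathbb G_m$ on its fibers at split points. They are
\begin{equation}\label{weights}
-2\ \text{ for }\cN,\qquad \pm1\ \text{ for }E_y,\qquad -\delta\ \text{ for }\Theta,\qquad 2\varepsilon-1\ \text{ for }\tau .
\end{equation}

The following is an instance of the quantization theorem \cite{Tel00,HL}. We include the proof because the exact bound matters to us.

\begin{lemma}\label{cross}
Let $\mathcal V\subset\cP$ be an open substack that contains $S=S_{\delta,\varepsilon}$ as a closed substack, and let $Y$ be a smooth variety. Let $\cG$ be a vector bundle on $\mathcal V\times Y$ whose weights along $S\times Y$ are less than $2\kappa$. Then restriction to $(\mathcal V\setminus S)\times Y$ is an isomorphism on the cohomology of $\cG$.
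\end{lemma}

\begin{proof}
The local cohomology of $\cG$ along $S\times Y$ is a single sheaf, in degree $\kappa$. It has an increasing exhaustive filtration with quotients $\cG\otimes\det\cN\otimes\Sym^j\cN$ for $j\geq0$, and these have negative weights. So it suffices to show that a vector bundle on $S\times Y$ with negative weights has no cohomology.

We may check this over small affine open subsets of $\Pic^{\deg L_1}C\times Y$. The stratum parameterizes extensions of $L_2$ by $L_1$, together with a splitting at $x$ when $\varepsilon=0$. Over such an open subset, represent $R\Gamma(C,L_1\otimes L_2^{-1}((\varepsilon-1)x))$ by a complex of vector bundles $V^0\to V^1$. Then $S\times Y$ becomes the quotient $[V^1/(V^0\rtimes\mathbb G_m)]$, where both $V^i$ have weight $2$.

Functions on $V^0$ and $V^1$ have weights $\leq0$. By the graded Nakayama lemma, the sections of our bundle over $V^1$ have negative weights. The same then holds for every term of the standard complex that computes their $V^0$-cohomology. Its $\mathbb G_m$-invariant part is therefore zero.
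\end{proof}

\begin{proposition}\label{wallcrossing}
Assume $N<2g-2$ and $\ell\geq-2$. For all $\mathbf y\in C^N$ and all $i$,
\[
H^i(\cH,\Theta^\ell\otimes E_{\mathbf y})\ \cong\ H^i(\cB,\Theta^\ell\otimes E_{\mathbf y})\ \cong\ H^{i+1}(\cH,\Theta^\ell\otimes\tau^2\otimes E_{\mathbf y}).
\]
\end{proposition}

\begin{proof}
With $\cP$ in place of $\cH$, this is the projection formula for $q$. By \eqref{weights}, the weights of both bundles along $S_{\delta,\varepsilon}$ are at most
\[
N-\ell\delta+2\varepsilon<2g-2+2\delta+2\varepsilon=2\kappa .
\]
The codimension of the strata tends to infinity with $\delta$. So, in a given degree, we may remove all strata with large $\delta$ without changing cohomology. Finitely many strata remain, and we remove them one at a time by Lemma~\ref{cross}.
\end{proof}

The complement of $\cH$ in $q^{-1}(\Bss)$ is empty for odd $d$, and it equals $S_{0,1}$ for even $d$. Applying Lemma~\ref{cross} to $\cO$, and then Proposition~\ref{wallcrossing} and Theorem~\ref{teleman}, we recover the well-known equality
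\begin{equation}\label{acyclic}
R\Gamma(\Bss,\cO)=\CC .
\end{equation}

\subsection{Tensor products of Picard complexes}

\begin{theorem}\label{vanishing}
Let $P_1,\dots,P_N$ be Picard complexes, with $0\leq N<2g-2$. Let $s\geq1$, and let $\vartheta$ be an ample line bundle on $J$. Then
\[
H^i\big(\cM,\ (\Theta^{-s}\boxtimes\vartheta^{-1})\otimes P_1\otimes\dots\otimes P_N\big)=0\qquad\text{for }i<\dim\cM .
\]
\end{theorem}

\begin{proof}
By the K\"unneth formula, a tensor product of $N$ Picard complexes is the pushforward of a vector bundle on $\cM\times C^N$. Over $\mathbf y\in C^N$, that bundle is a direct sum of copies of $E_{\mathbf y}\boxtimes\eta$, for some $\eta\in\Pic^0J$ depending on $\mathbf y$.

Along $S_{0,1}$ the weight of $\Theta$ is zero, and $N<2g=2\kappa$. Pulling back by $q$ and applying Lemma~\ref{cross} with $Y=J\times C^N$, we may thus compute our group on $\cH\times J$ instead of $\cM$. We now push forward to $C^N$ first. This commutes with derived restriction to points.

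If $s\leq2$, then $R\Gamma(\cH,\Theta^{-s}\otimes E_{\mathbf y})=0$ for all $\mathbf y$, by Propositions~\ref{wallcrossing} and~\ref{bwb}. The pushforward to $C^N$ is then zero, and the cohomology vanishes in every degree.

Let $s\geq3$, and write $P_j^\vee=\widetilde P_j[1]$, where $\widetilde P_j$ is a Picard complex. The stack $\cH\times J$ has dimension $\dim\cM+1$. By \eqref{canonical} and Serre duality, our group is dual to
\[
H^{t}\big(\cH\times J,\ ((\Theta^{s-4}\otimes\tau^2)\boxtimes\vartheta)\otimes\widetilde P_1\otimes\dots\otimes\widetilde P_N\big),\qquad t=\dim\cM+1-i+N\geq N+2 .
\]
This equals $H^t(C^N,\mathcal C)$, where $\mathcal C$ is a perfect complex whose derived fiber at $\mathbf y$ is a direct sum of copies of
\[
R\Gamma(\cH,\Theta^{s-4}\otimes\tau^2\otimes E_{\mathbf y})\otimes R\Gamma(J,\vartheta\otimes\eta).
\]
The second factor lies in degree $0$, since $\vartheta\otimes\eta$ is ample. The first lies in degrees at most $N+1-\#\mathbf y$, by Propositions~\ref{wallcrossing} and~\ref{bwb}. By Nakayama's lemma, the $r$-th cohomology sheaf of $\mathcal C$ is therefore supported on the locus $\#\mathbf y\leq N+1-r$. That locus has dimension at most $N+1-r$. The hypercohomology spectral sequence now gives $H^t(C^N,\mathcal C)=0$ for $t>N+1$.
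\end{proof}

\section{Connectedness theorems}

We keep the notation of Subsection~\ref{BNdata}. Recall that $\beta_J=\dim\cM-c$, and that $N_0$ was defined in \eqref{N0}.

\begin{theorem}\label{lefschetz}
Assume $N_0<2g-2$. Then the map $H^i(\cM,\cO)\to H^i(\cM,\cR)$ is bijective for $i<\beta_J$ and injective for $i=\beta_J$. In particular $Z$ is nonempty if $\beta_J\geq0$, and connected if $\beta_J>0$.
\end{theorem}

\begin{proof}
In types~I and~III, Lemma~\ref{det} gives $\Pi\cong\Theta^{-\rk U}\boxtimes\vartheta^{-1}$ with $\vartheta$ ample. In type~II it gives $\Pi^2\cong\Theta^{-2}$, and so $\Pi\cong\Theta^{-1}$ because $\Pic\Bss$ has no torsion.

Let $\Pi^s\otimes Q[m]$ be one of the complexes in Theorem~\ref{filtration}. By Theorem~\ref{vanishing}, its $H^i$ vanishes when $i+m<\dim\cM$. Since $m\leq c$, this holds for all $i<\beta_J$. So the cone of $\cO\to\cR$ has no cohomology in degrees less than $\beta_J$, which is the first assertion. The second follows from $H^0(\cM,\cO)=\CC$ and Lemma~\ref{criterion}.
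\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
Let $C$ be any smooth curve of genus $g\geq2$. A locus $B^k(L,U)$ of type II or III is nonempty if $\beta\geq0$, and connected if $\beta>0$.
\end{theorem}

\begin{proof}
The locus is the image of $Z$, so it is enough to check the hypothesis of Theorem~\ref{lefschetz}. This is clear for $k=1$. In general, $\beta\geq0$ means $2g-2\geq2c/3$.

In type~II with $k\geq2$ we have $2c/3=k(k-1)/3>(k-1)^2/4=N_0$.

In type~III with $k\geq4$ we have $2c/3=k(k+1)/3>(k+1)^2/4=N_0$. For $k=2$ the hypothesis holds when $g\geq3$, and for $k=3$ it holds when $g\geq4$. This leaves $(g,k)=(2,2)$ and $(3,3)$, where $\beta=0$ and only existence is claimed. In the first case take $\cO_C(p)\oplus K(-p)$, for a point $p\in C$. In the second take the dual of the kernel of $H^0(K)\otimes\cO_C\to K$, which is semistable on every curve by \cite{PR}.
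\end{proof}

\subsection{The case of a general curve}
We use two results from the literature. Let $C$ be a general curve.
\begin{enumerate}
\item[(a)] For every semistable rank two bundle $E$ with determinant $K$, the Petri map $\Sym^2H^0(E)\to H^0(\Sym^2E)$ is injective \cite{Tei08}.
\item[(b)] If $k\geq5$, the stable bundles are dense in $B^k(K,\cO_C)$. If $k\leq4$ and $\beta>0$, this locus contains a stable bundle. Both statements are in \cite[Section~3]{LNP}.
\end{enumerate}
We give $B^k(K,\cO_C)$ its reduced structure.

\begin{corollary}\label{general}
Let $C$ be general, and assume $\beta=3g-3-\binom{k+1}2>0$. Then $B^k(K,\cO_C)$ is an irreducible normal projective variety of dimension $\beta$, whose general point is stable, and
\[
H^i\big(B^k(K,\cO_C),\cO\big)=0\qquad\text{for }0<i<\beta .
\]
In particular, the locus of stable rank two bundles with determinant $K$ and at least $k$ sections is irreducible.
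\end{corollary}

\begin{proof}
At a point where $A\cap B=H^0(E)$, the tangent space of $\fU$ is $\Sym^2H^0(E)^\vee$. The differential of $f\colon\Bss\to\fU$ is given by cup product, and it is the transpose of the Petri map \cite{BF,Muk01}. By (a) it is surjective everywhere, so $f$ is smooth.

Locally in the smooth topology, the image of $G_k$ in $\fU$ is the variety of symmetric matrices of corank at least $k$, and $G_k$ is its standard resolution. This variety is normal, has rational singularities, and has codimension $\binom{k+1}2$ \cite[Section~6.3]{Wey}. Hence $Z$, with its reduced structure, is normal of dimension $\beta$, and $\cR\cong\cO_Z$.

We saw in the proof of Theorem~\ref{main} that Theorem~\ref{lefschetz} applies. So $Z$ is connected, hence irreducible. By \eqref{acyclic} we also get $H^i(Z,\cO_Z)=0$ for $0<i<\beta$. The map $Z\to B^k(K,\cO_C)$ is a good moduli space, so the target is irreducible and normal, and its structure sheaf has the same cohomology as $\cO_Z$ \cite{Alp}. By (b), the stable bundles form a nonempty open subset. Over it $Z$ is a $\mu_2$-gerbe, so the dimension is $\beta$.
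\end{proof}

\begin{example}
Let $k=7$, and let $C$ be general of genus $11$ or $12$. No line bundle of degree $g-1$ has four sections, so all points of $Z$ are stable. Since $f$ is smooth and $\binom92>3g-3$, none of them has eight sections. Thus $Z$ is smooth, with normal bundle $\Sym^2W^\vee$, where $W=\pi_*E$ has rank $7$. On $Z$ we have $\Theta\cong(\det W^\vee)^2$, so $\omega_Z\cong\Theta^{-4}\otimes(\det W^\vee)^8$ is trivial.

For $g=11$, Corollary~\ref{general} recovers Mukai's result that $B^7(K,\cO_C)$ is a K3 surface \cite{Muk96}. For $g=12$ it shows that $B^7(K,\cO_C)$ is a connected Calabi--Yau fivefold with $h^{1,0}=\dots=h^{4,0}=0$.
\end{example}

\subsection{The case of arbitrary determinant}
Let $B^k(d,U)$ be the locus of polystable bundles with $h^0(E\otimes U)\geq k$ in the moduli space of all semistable bundles of rank two and degree $d$. Its expected dimension is $4g-3-kk'$.

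\begin{corollary}\label{typeI}
Let $C$ be any curve of genus $g\geq2$, and let $L$, $U$ and $k$ be of type I. Assume that
\begin{equation}\label{window}
s(k+k'-2s)<2g-2\qquad\text{for all integers }1\leq s\leq\min(k,k').
\end{equation}
\begin{enumerate}
\item The locus $B^k(L,U)$ is nonempty if $kk'\leq3g-3$, and connected if $kk'<3g-3$.
\item The locus $B^k(d,U)$ is nonempty if $kk'\leq4g-3$, and connected if $kk'<4g-3$.
\end{enumerate}
Condition \eqref{window} holds whenever $(k+k')^2<16(g-1)$. In particular it holds if $kk'<3g-3$ and $1/3\leq k/k'\leq3$, and also if $k=k'$ and $4g-3-k^2\geq2$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{lefschetz}, with $J$ a point for (1) and with $J=\Pic^0C$ for (2). In the latter case the map $(E,\xi)\mapsto E\otimes\xi$ sends $Z$ onto $B^k(d,U)$. For the last claims, note that $s(k+k'-2s)\leq(k+k')^2/8$, and that $(k+k')^2\leq16kk'/3$ when $1/3\leq k/k'\leq3$.
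\end{proof}

We conclude by showing that \eqref{window} cannot be dropped from (1), or even replaced by the weak inequality.

\begin{example}\label{sharp}
Let $C$ be general of genus $g\geq5$, let $L$ be a line bundle of degree $g-1$ without sections, and take $U=\cO_C$ and $k=2$. Then $k'=g+1$, so $\beta=g-5\geq0$ and $N_0=2g-2$. Two independent sections of a bundle $E\in\SU(L)$ would have zero wedge product. They would thus lie in a line subbundle, whose degree is at most $(g-1)/2$ by semistability. A general curve has no such pencil, so $B^2(L,\cO_C)$ is empty. It follows that the bound $N<2g-2$ in Theorem~\ref{vanishing} is optimal.
\end{example}

\end{document}
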